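\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The Q-tensor system without viscosity]{Uniqueness and global regularity for the full\\ coupled Euler and Q-tensor system in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the planar Beris--Edwards system for nematic liquid crystals is globally well posed without viscosity, for every flow-alignment parameter $0<|\xi|<1$ and for data of any size. Solutions of finite enstrophy exist, are unique, preserve higher regularity and are the limits of the viscous solutions. The statement is false for $\xi=0$, so an arbitrarily weak alignment restores uniqueness in a class where the forced Euler equations lose it. The proof rests on a hidden dissipation, given by a degenerate Beltrami operator, which controls the cubic terms of the Euler equations.
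\end{abstract}

\maketitle

\section{Introduction}

The Beris--Edwards system \cite{BE} describes a nematic liquid crystal by a velocity $u$ and an order parameter $Q$, which takes values in the space $S_0$ of symmetric traceless matrices. Its planar theory, including the uniqueness theorem of De Anna and Zarnescu \cite{DZ}, relies on the viscosity of the fluid. The aim of this article is to show that the viscosity can be removed altogether. We first recall the equations and state the result.

On $\R_+\times\R^2$ the system reads
\begin{equation}\label{system}
\begin{aligned}
\partial_tQ+u\cdot\nabla Q-S(\nabla u,Q)&=\Gamma H,\\
\partial_tu+u\cdot\nabla u+\nabla\Pi&=\nu\Delta u+\lambda\Div(\tau+\sigma)+f,\qquad \Div u=0 .
\end{aligned}
\end{equation}
Here $f$ is a given force. Writing $D$ and $\Omega$ for the symmetric and skew parts of $\nabla u$, and $M=Q+\frac12 Id$, we have
\begin{align*}
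H&=L\Delta Q-aQ+b\big[Q^2-\tfrac12\tr(Q^2)Id\big]-c\,Q\tr(Q^2),\\
S(\nabla u,Q)&=(\xi D+\Omega)M+M(\xi D-\Omega)-2\xi M\tr(Q\nabla u),\\
\tau&=-\xi(MH+HM)+2\xi M\tr(QH)-L\nabla Q\odot\nabla Q,\qquad \sigma=QH-HQ .
\end{align*}
The constants satisfy $\Gamma,L,\lambda,c>0$, $a,b\in\R$ and $\nu\geq0$. The parameter $\xi$ measures how strongly a strain aligns the molecules. For spheroids of aspect ratio $\ell$ its classical value is $(\ell^2-1)/(\ell^2+1)$, so the range $0<|\xi|<1$ corresponds to all spheroids other than spheres.

\medskip
\noindent{\bf Definition of solutions.} {\it A finite enstrophy solution is a distributional solution of \eqref{system} such that, for every $T>0$,
\begin{equation}\label{class}
u\in L^\infty(0,T;H^1),\qquad Q\in L^\infty(0,T;H^2)\cap L^2(0,T;H^3).
\end{equation}}
By the equations, such a pair is continuous in time with values in $L^2\times H^1$. The initial data are understood in this sense. Our main result is the following.

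\begin{theorem}\label{main}
Let $0<|\xi|<1$ and $0\le\nu\le1$. Take $u_0\in H^1(\R^2)$ with $\Div u_0=0$, $Q_0\in H^2(\R^2;S_0)$ and $f\in L^1_{loc}(\R_+;H^1)$.
\begin{enumerate}
\item[(i)] The system \eqref{system} has exactly one global finite enstrophy solution with data $(u_0,Q_0)$. The norms in \eqref{class}, and the norm of $S(\nabla u,Q)$ in $L^2(0,T;H^1)$, are bounded independently of $\nu$.
\item[(ii)] If $(u_0,Q_0)\in H^k\times H^{k+1}$ and $f\in L^1_{loc}(\R_+;H^k)$ for an integer $k\geq2$, then
\[
u\in L^\infty(0,T;H^k),\qquad Q\in L^\infty(0,T;H^{k+1})\cap L^2(0,T;H^{k+2})
\]
for every $T$, uniformly in $\nu$. In particular, smooth solutions do not blow up when $\nu=0$.
\item[(iii)] Let $(u',Q')$ be the solution with data $(u_0',Q_0')$, viscosity $\nu'\in[0,1]$ and the same force. Then
\[
\sup_{t\le T}\big(\|u-u'\|_{L^2}+\|Q-Q'\|_{H^1}\big)\le C\big(\|u_0-u_0'\|_{L^2}+\|Q_0-Q_0'\|_{H^1}+|\nu-\nu'|\big)^{\theta}.
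\]
The constants $C,\theta>0$ depend only on $T$, on the material constants, and on bounds for the data in $H^1\times H^2$ and for $f$ in $L^1(0,T;H^1)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{sharp}
The assumption $\xi\neq0$ is necessary. If $\xi=\nu=0$, then $Q\equiv0$ reduces \eqref{system} to the Euler equations. Vishik \cite{V} (see also \cite[Chapter 1]{ABC}) proved that for each $2<p<\infty$ there are an initial datum and a divergence-free force $f\in L^1_tL^2$, with $\operatorname{curl}f\in L^1_t(L^1\cap L^p)$, for which these equations have several solutions $u\in L^\infty_tL^2$ with vorticity in $L^\infty_t(L^1\cap L^p)$. These solutions satisfy \eqref{class} and $f\in L^1_tH^1$, so (i) fails for $\xi=0$.

We do not treat $|\xi|\geq1$, nor inviscid data that merely have finite energy, nor the three-dimensional problem.
\end{remark}

For $\nu>0$, Paicu and Zarnescu obtained global weak and smooth solutions in the plane, for $\xi=0$ in \cite{PZ1} and for small $\xi$ in \cite{PZ2}. Strong periodic solutions for arbitrary $\xi$ were constructed in \cite{CRWX}, and uniqueness of weak solutions is the subject of \cite{DZ}. For recent results with arbitrary $\xi$ in three dimensions see \cite{YZ,ZSX}. All these works use the viscous dissipation, and their estimates degenerate as $\nu\to0$. We know of no earlier large-data well-posedness result for \eqref{system} with $\nu=0$.

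Inviscid fluids coupled to a diffusing field have been studied in other models. For the Boussinesq system \cite{HKR}, and for a model of Oldroyd-B type \cite{ER}, global regularity comes from a modified vorticity that solves a transport equation and can be bounded in $L^\infty$. For resistive magnetohydrodynamics an enstrophy bound is classical \cite{Ko,CW}, but it does not by itself give uniqueness or regularity. In \eqref{system} the vorticity is forced by four derivatives of $Q$, with coefficients that depend on $Q$, and our proof does not go through a maximum principle for it.

We use instead the fact that a velocity gradient distorts $Q$, and that the distortion is then dissipated. A cross term in the energy, in the spirit of the compensating functions of Shizuta and Kawashima \cite{SK}, converts this into a dissipation of $S(\nabla u,Q)$. Two difficulties remain.
\begin{itemize}
\item \emph{The hidden dissipation is degenerate.} Identify $u$ and $Q$ with complex functions $u$ and $q$. What we control is
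\[
N=\xi\nabla u-q\nabla\bar u ,
\]
where the bar is complex conjugation. At points where $|q|=|\xi|$, the quantity $N$ vanishes on shear flows in a direction determined by $q$. Nothing prevents the solution from staying near such states.
\item \emph{There is no maximum principle for $Q$.} As a result, the direct enstrophy estimate loses the square of a logarithm, which is too much for Osgood's lemma.
\end{itemize}
The first difficulty is resolved by the algebra of the Euler nonlinearity: the source of the pressure and the stretching term both vanish on the degenerate shear flows, and they can be bounded pointwise in terms of $N$. This is a version, with a variable and unknown direction, of the structure familiar from flows with horizontal viscosity \cite{DP}. For the second difficulty we use the hidden dissipation with a weight that is a negative power of the logarithm of the enstrophy. We then choose a Lebesgue exponent of double-logarithmic size, a device that we borrow from \cite{PZ2,DZ}. The last step of the uniqueness proof is Yudovich's argument \cite{Y}.

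The paper is organised as follows. Section 2 contains the energy law and the algebraic facts. In Section 3 we prove the a priori estimates and construct the solutions. Section 4 is devoted to uniqueness and stability. The standard inequalities that we use are collected in the Appendix.

\subsection*{Notations and conventions}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $\|\cdot\|=\|\cdot\|_2$, and $\la\cdot,\cdot\ra$ for the real $L^2$ product. Vectors in $\R^2$ are identified with complex numbers, so that $z\cdot w=\operatorname{Re}(\bar zw)$. We set $(\nabla u)_{ij}=\partial_ju_i$, $(\nabla Q\odot\nabla Q)_{ij}=\tr(\partial_iQ\,\partial_jQ)$ and $D_t=\partial_t+u\cdot\nabla$. Repeated indices are summed. The Leray projector is $\PP$, and we may assume $f=\PP f$. For $p\geq4$ we define $\tilde p$ and $p^*$ by
\[
\frac1p+\frac1{\tilde p}=\frac12,\qquad \frac1p+\frac1{p^*}=1 .
\]
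The constants $C$ and $c_0>0$, and those implicit in $\lesssim$, never depend on $\nu$ or on the parameters $p$ and $n$ used below.

\section{The energy law and the structure of the coupling}

\subsection{Complex form of the system}
Write
\[
Q=\frac12\begin{pmatrix}q_1&q_2\\ q_2&-q_1\end{pmatrix},\qquad q=q_1+iq_2 ,
\]
and associate with a vector field $v$ its strain and its vorticity,
\[
d=(\partial_1v_1-\partial_2v_2)+i(\partial_1v_2+\partial_2v_1),\qquad \omega=\partial_1v_2-\partial_2v_1 .
\]
For traceless symmetric $2\times2$ matrices we have $DQ+QD=\tr(DQ)Id$. Hence the $b$-term in $H$ vanishes, and for divergence-free $v$ the tensor $S(\nabla v,Q)$ corresponds to
\begin{equation}\label{A}
\Aa v=B(q)\nabla v:=\xi\big(d-(q\cdot d)q\big)+i\omega q .
\end{equation}
We take \eqref{A} as the definition of the linear map $B(q)$ on all $2\times2$ matrices. It is a quadratic polynomial in $q$, and $B(q)Id=0$. The adjoint of $\Aa$ is $\Aa^*r=-\Div(B(q)^*r)$.

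The stress satisfies $(\tau+\sigma):G=-H:S(G,Q)-L(\nabla Q\odot\nabla Q):G$ for every traceless matrix $G$. After rescaling time and velocity by $\Gamma L$ and renaming the constants, \eqref{system} therefore becomes
\begin{equation}\label{complex}
\begin{aligned}
D_tq&=\Aa u+h,\qquad h=\Delta q+F(q),\qquad F(q)=-(a+c|q|^2)q,\\
D_tu+\nabla\Pi&=\nu\Delta u+\lambda(\Aa^*h-\Delta q\cdot\nabla q)+f,\qquad\Div u=0 .
\end{aligned}
\end{equation}
Here $\Delta q\cdot\nabla q$ is the vector with components $\Delta q\cdot\partial_jq$, and $\nu$ ranges over a bounded interval. We call a solution \emph{smooth} if it belongs to $C^1([0,T];H^k)$ for every $k$.

\subsection{The energy estimate}
\begin{proposition}\label{energy}
Every smooth solution on $[0,T]$ satisfies
\[
\sup_{t\le T}\big(\|u\|+\|q\|_{H^1}\big)+\int_0^T\|q\|_{H^2}^2\,dt\le C,
\]
where $C$ depends only on $T$, the material constants, $\|u_0\|$, $\|q_0\|_{H^1}$ and $\|f\|_{L^1L^2}$.
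\end{proposition}

\begin{proof}
Let $\Psi(q)=\frac a2|q|^2+\frac c4|q|^4$. Testing \eqref{complex} with $-\lambda h$ and $u$ gives
\[
\frac{d}{dt}\Big[\frac12\|u\|^2+\lambda\int\Big(\frac12|\nabla q|^2+\Psi(q)\Big)\Big]+\nu\|\nabla u\|^2+\lambda\|h\|^2=\la f,u\ra .
\]
Choose a smooth radial function $\phi(q)\geq0$, equal to a large multiple of $|q|^2$ on a large disc and constant outside a larger disc, such that $\Psi+\phi$ is comparable to $|q|^2+|q|^4$. The map $q\mapsto B(q)^*\phi'(q)$ is globally Lipschitz. One integration by parts therefore gives
\[
\frac d{dt}\int\phi(q)=\la\phi'(q),h\ra+\la B(q)^*\phi'(q),\nabla u\ra\lesssim\|q\|\|h\|+\|\nabla q\|\|u\| .
\]
Add $\lambda$ times this to the energy law and apply Gronwall's lemma. This bounds $(u,q)$ in $L^\infty(L^2\times H^1)$ and $h$ in $L^2L^2$. Finally, $\|\Delta q\|\lesssim\|h\|+\|q\|+\|q\|_6^3$.
\end{proof}

\subsection{A degenerate Korn inequality}
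For a divergence-free field $v$ we set
\[
N(v)=(N_1,N_2),\qquad N_k=\xi\partial_kv-q\,\partial_k\bar v .
\]
Since $(\partial_1+i\partial_2)v=d$ and $(\partial_1-i\partial_2)v=i\omega$, we have
\begin{equation}\label{W}
W:=N_1+iN_2=\xi d+i\omega q,\qquad \Aa v=W-(q\cdot W)q .
\end{equation}
Thus $W$ is a Beltrami operator applied to $v$, with coefficient $q/\xi$. The triangle inequality gives
\begin{equation}\label{triangle}
(|q|-|\xi|)\,|\nabla v|\le|N(v)| .
\end{equation}

\begin{lemma}\label{korn}
Let $|\xi|<1$. There is $C=C(\xi)$ such that, for all $q\in H^2$ and all divergence-free $v\in H^1$,
\[
\|N(v)\|\le C\big(\|\Aa v\|+\|v\nabla q\|\big).
\]
\end{lemma}

\begin{proof}
Let $w=\xi v-q\bar v$, so that $N_k=\partial_kw+\bar v\,\partial_kq$. By Plancherel's theorem $\|\nabla w\|=\|\partial_1w+i\partial_2w\|$. Hence
\begin{equation}\label{k1}
\|N(v)\|\le\|W\|+C\|v\nabla q\| .
\end{equation}

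Fix $\chi\in C_c^\infty((|\xi|,\infty))$ with $0\le\chi\le1$ and $\chi=1$ near $1$. The map $W\mapsto W-(q\cdot W)q$ has eigenvalues $1$ and $1-|q|^2$. So $|W|\lesssim|\Aa v|$ wherever $\chi(|q|)<1$.

When $|q|\in\operatorname{supp}\chi$, the identity $\Aa v\cdot iq=\xi\,d\cdot iq+\omega|q|^2$ gives $|\omega|\le\vartheta|d|+C|\Aa v|$ with a fixed $\vartheta<1$. At such points it follows that $|W|^2\le C_1(|d|^2-\omega^2)+C_2|\Aa v|^2$. Since $|d|^2-\omega^2=-4\det\nabla v$, we obtain everywhere
\[
|W|^2\le C|\Aa v|^2-4C_1\,\chi(|q|)\det\nabla v .
\]
The determinant is a divergence, and by \eqref{triangle} we have $|\nabla v|\lesssim|N(v)|$ when $|q|\in\operatorname{supp}\chi$. Integrating by parts,
\[
\|W\|^2\lesssim\|\Aa v\|^2+\|v\nabla q\|\,\|N(v)\| .
\]
Together with \eqref{k1}, this proves the lemma.
\end{proof}

\subsection{The Euler nonlinearity}
The next lemma is where we use $\xi\ne0$.

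\begin{lemma}\label{null}
Let $\xi\neq0$, and let $u$ be divergence free, with vorticity $\omega$ and symmetric gradient $D$. Put $N=N(u)$. Then, pointwise and for every vector $\zeta\in\R^2$,
\begin{align}
|\det\nabla u|&\le C|\nabla u|\,|N|,\label{det}\\
|\zeta\cdot D\zeta|&\le C\big(|N|\,|\zeta|^2+|\omega|\,|\zeta|\,|\xi\zeta-q\bar\zeta|\big),\label{stretch}
\end{align}
with $C=C(\xi)$.
\end{lemma}

\begin{proof}
Since $\det\nabla u=\operatorname{Im}(\partial_1\bar u\,\partial_2u)$, the terms containing $q$ cancel in
\[
\operatorname{Im}(\partial_1\bar u\,N_2-\partial_2\bar u\,N_1)=2\xi\det\nabla u .
\]
This gives \eqref{det}.

Next, $2\,\zeta\cdot D\zeta=\operatorname{Re}(\bar d\zeta^2)$, and $\xi\bar d=\overline W+i\omega\bar q$ by \eqref{W}. With $w=\xi\zeta-q\bar\zeta$ we have $\bar q\zeta=\xi\bar\zeta-\bar w$. As $\operatorname{Re}(i|\zeta|^2)=0$, we find
\[
2\xi\,\zeta\cdot D\zeta=\operatorname{Re}(\overline W\zeta^2)-\omega\operatorname{Re}(i\zeta\bar w),
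\]
which gives \eqref{stretch}.
\end{proof}

\section{The existence of global solutions}

From now on $0<|\xi|<1$.

\subsection{The enstrophy estimate}
\begin{proposition}\label{enstrophy}
Every smooth solution on $[0,T]$ satisfies
\begin{equation}\label{bounds}
\sup_{t\le T}\big(\|u\|_{H^1}+\|q\|_{H^2}\big)+\int_0^T\mu^2\,dt\le C,
\end{equation}
where
\[
\mu=1+\|q\|_{H^3}+\|D_tq\|_{H^1}+\|N(u)\|_{H^1}.
\]
The constant depends only on $T$, the material constants, $\|u_0\|_{H^1}$, $\|q_0\|_{H^2}$ and $\|f\|_{L^1H^1}$.
\end{proposition}

\begin{proof}
Write $S=\Aa u$, $N=N(u)$ and $B=B(q)$, and set
\begin{gather*}
y=1+\|\nabla u\|^2+\lambda\|\Delta q\|^2,\qquad X=\sqrt y,\qquad A=1+\|q\|_{H^2},\\
Y=\|\nabla\Delta q\|,\qquad Z=\|\nabla S\|,\qquad G=X\|\nabla q\|_\infty .
\end{gather*}
By Proposition~\ref{energy}, $A$ is bounded in $L^2(0,T)$, $A\lesssim X$, and $\|q\|_p$ is bounded for each fixed $p\in[2,\infty)$. In particular $\|\nabla P(q)\|\lesssim A$ for every polynomial $P$.

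Let $n$ be a large number. We work on a time interval on which $y\le e^{2n}$. By \eqref{BG},
\begin{equation}\label{logs}
\|q\|_\infty\lesssim\sqrt n,\qquad G\lesssim\sqrt n\,AX+e^{-n}Y .
\end{equation}
Lemma~\ref{korn}, applied to $v=\partial_ku$, then gives
\begin{equation}\label{gradN}
\|N\|\lesssim\sqrt n\,X,\qquad\|\nabla N\|\lesssim Z+\sqrt n\,G .
\end{equation}

\medskip
\noindent\emph{Step 1: the direct estimate.}
We test the equations with $\lambda\Delta^2q$ and $-\Delta u$. In two dimensions $\la u\cdot\nabla u,\Delta u\ra=0$. The two terms containing $\Delta u\cdot\nabla q$ cancel. We are left with
\begin{align*}
\frac{y'}2+\lambda Y^2+\nu\|\Delta u\|^2={}&\lambda\la\Delta q,\Delta S-B\nabla\Delta u\ra-2\lambda\la\Delta q,\partial_ku\cdot\nabla\partial_kq\ra\\
&-\lambda\la\nabla\Delta q,\nabla F\ra-\lambda\la\Delta(B^*F),\nabla u\ra+\la\nabla f,\nabla u\ra .
\end{align*}
The commutator in the first term is
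\[
\Delta S-B\nabla\Delta u=2\partial_k\big((\partial_kB)\nabla u\big)-(\Delta B)\nabla u ,
\]
where $|\nabla B|\lesssim(1+|q|)|\nabla q|$ and $|\Delta B|\lesssim(1+|q|)|\Delta q|+|\nabla q|^2$. By \eqref{GN} we have $\|\nabla^2q\|_4^2\lesssim AY$ and $\|\nabla q\|_8^2\lesssim A^{3/2}$. The part of the first term that contains $\Delta B$, together with the second, third and fourth terms, is therefore bounded by a constant times
\[
\sqrt n\,AXY+A^2XY^{1/2}+X\big(A^{1/2}Y^{1/2}+A^{3/2}\big).
\]
Since $A\lesssim X$, this is at most $\delta Y^2+C_\delta\,nA^2y$ for any $\delta>0$.

By \eqref{triangle}, the remaining part of the first term is bounded by
\[
CY\big\|(1+|q|)|\nabla u||\nabla q|\big\|\lesssim Y\big(G+\|N\nabla q\|\big).
\]
Take $p=\log n$ and $\vartheta=2/p$, so that $n^{\vartheta}=e^2$. Then \eqref{GN} and Young's inequality give
\begin{align*}
\|N\nabla q\|\le\|\nabla q\|_p\|N\|_{\tilde p}
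&\lesssim\sqrt p\,\big(A\|N\|\big)^{1-\vartheta}\big(n^{-3}\|\nabla N\|\big)^{\vartheta}\\
&\lesssim\sqrt p\,A\|N\|+n^{-3}\|\nabla N\| .
\end{align*}
Using \eqref{logs} and \eqref{gradN}, we conclude that for large $n$
\begin{equation}\label{direct}
y'+\lambda Y^2+2\nu\|\Delta u\|^2\le C\big(n\log n\,A^2+\|\nabla f\|\big)y+Cn^{-6}Z^2 .
\end{equation}

\medskip
\noindent\emph{Step 2: the hidden dissipation.}
Let $J=\la\Delta q,S\ra$. Then $|J|\lesssim ny$ and
\[
J'=\la D_t\Delta q,S\ra+\la\Delta q,B'(q)[D_tq]\nabla u\ra+\la\Delta q,B\,D_t\nabla u\ra .
\]
Since $\Div u=0$,
\[
D_t\Delta q=\Delta(S+h)-\partial_k(\partial_ku\cdot\nabla q)-\partial_j(\partial_ku_j\,\partial_kq).
\]
Hence
\[
\la D_t\Delta q,S\ra\le-Z^2+CZ(Y+A+G).
\]

For the third term of $J'$ we use $D_t\nabla u=\nabla D_tu-(\nabla u)^2$. The matrix $(\nabla u)^2=-\det(\nabla u)Id$ is annihilated by $B$. Moreover
\[
D_tu=-\nabla\Pi_0+\nu\Delta u+\lambda\PP(\Aa^*h-\Delta q\cdot\nabla q)+f,\qquad\Delta\Pi_0=2\det\nabla u .
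\]
The third term therefore equals
\[
\big\la\PP\Aa^*\Delta q,\,\nu\Delta u+\lambda(\Aa^*h-\Delta q\cdot\nabla q)\big\ra+\la\Delta q,B\nabla f\ra-\la B^*\Delta q,\nabla^2\Pi_0\ra .
\]
The $L^2$ norms of $\Aa^*\Delta q$, $\Aa^*h$ and $\Delta q\cdot\nabla q$ are all $\lesssim nY+\sqrt n\,G+A$. Also $|\la\Delta q,B\nabla f\ra|\lesssim n\|\nabla f\|y$.

It remains to estimate the pressure term and the second term of $J'$. The Calder\'on--Zygmund inequality holds uniformly for exponents in $[4/3,2]$. Using it together with \eqref{det}, we bound these two terms by
\[
Cn\,\|\Delta q\|_{\tilde n}\,X\big(\|N\|_n+\|D_tq\|_n\big).
\]
For $w=N$ and for $w=D_tq$ we have $\|w\|\lesssim nX\le ne^n$, so $\|w\|^{2/n}\lesssim1$. Then \eqref{GN} gives
\[
\|\Delta q\|_{\tilde n}\|w\|_n\lesssim\sqrt n\,A\,Y^{2/n}\|\nabla w\|^{1-2/n}\le\sqrt n\,A\,(Y+\|\nabla w\|).
\]
Since $\|\nabla D_tq\|\lesssim Z+Y+A$, the two terms are $\lesssim n^{3/2}AX(Y+Z+A+\sqrt n\,G)$. Collecting everything and using \eqref{logs}, we obtain
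\begin{equation}\label{hidden}
J'+\tfrac12Z^2\le Cn^3(Y^2+A^2y)+\nu\|\Delta u\|^2+Cn\|\nabla f\|\,y .
\end{equation}

\medskip
\noindent\emph{Step 3: conclusion.}
For large $n$, the function $y_n=y+n^{-4}J$ lies between $y/2$ and $2y$. By \eqref{direct} and \eqref{hidden},
\begin{equation}\label{yn}
y_n'+\frac\lambda2Y^2+\frac{Z^2}{4n^4}\le C\big(n\log n\,A^2+\|\nabla f\|\big)y_n\qquad\text{as long as }y\le e^{2n}.
\end{equation}
For large $j$, let $t_j$ be the first time at which $y=\exp(2^j)$. If $t_{j+1}\le T$, integrating \eqref{yn} with $n=2^j$ gives
\[
2^j-\log4\le Cj2^j\int_{t_j}^{t_{j+1}}A^2\,dt+C .
\]
Thus $\int_{t_j}^{t_{j+1}}A^2\,dt\geq c_0/j$. The harmonic series diverges, while $\int_0^TA^2\,dt\le C$. So $t_j\le T$ is possible only for $j$ below a fixed bound, and $y\le C$ on $[0,T]$.

We may now use \eqref{yn} on all of $[0,T]$ with one fixed $n$. It bounds $Y$ and $Z$ in $L^2(0,T)$. By \eqref{gradN} and the equation for $q$, the function $\mu$ is then bounded in $L^2(0,T)$.
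\end{proof}

\subsection{A linear estimate}
Higher derivatives of a solution, and differences of two solutions, satisfy a system of the form
\begin{equation}\label{linear}
\begin{aligned}
D_tr&=\Delta r+\Aa v+g,\\
D_tv+\nabla\pi&=\nu\Delta v+\lambda\Aa^*\Delta r+f_0+f_1,\qquad\Div v=0 .
\end{aligned}
\end{equation}
Here $D_t$, $\Aa$ and $N(\cdot)$ are built from a fixed pair $(u,q)$ satisfying \eqref{bounds}, and $\mu$ may be replaced by any larger function in $L^2(0,T)$. We set
\[
E=\|v\|^2+\lambda\|\nabla r\|^2+\|r\|^2,\qquad R=\|r\|_{H^2},
\]
and assume that
\begin{equation}\label{sources}
\|g\|\lesssim\mu E^{1/2}+E^{1/4}R^{1/2},\qquad\|f_0\|\lesssim\mu R .
\end{equation}
We also allow $(v,r)$ to be a finite family of solutions. In that case all squared norms and scalar products are summed over the family.

\begin{lemma}\label{lin}
Let $(v,r)\in L^\infty(0,T;H^1\times H^2)$ solve \eqref{linear}. Assume \eqref{sources} and $f_1\in L^2(0,T;H^{-1})$. Then
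\begin{equation}\label{lin1}
E'+2\nu\|\nabla v\|^2+c_0R^2\le C\mu^2E+2\la f_1,v\ra .
\end{equation}
Moreover, there is $\varepsilon>0$ such that $\tilde E=E-\varepsilon\la r,\Aa v\ra$ lies between $E/2$ and $2E$, and for every $p\geq4$
\begin{equation}\label{lin2}
\tilde E'+c_0\big(R^2+\|N(v)\|^2\big)\le C\mu^2E+Cp\,\big\||\nabla u||v|\big\|_{p^*}^2+\la f_1,2v-\varepsilon\PP\Aa^*r\ra .
\end{equation}
Finally,
\begin{equation}\label{Astar}
\|\PP\Aa^*r\|\lesssim E^{1/2},\qquad\|\PP\Aa^*r\|_{H^1}\lesssim R,\qquad\|\PP\Aa^*r\|_p\lesssim\sqrt p\,R .
\end{equation}
\end{lemma}

\begin{proof}
Put $\Theta=B(q)^*r$, so that $\Aa^*r=-\Div\Theta$. Multiplication by $B(q)$ is bounded on $H^1$ and on $H^2$. Hence $\|\Theta\|_{H^1}\lesssim E^{1/2}$ and $\|\Theta\|_{H^2}\lesssim R$, and \eqref{Astar} follows from \eqref{GN}. The equations give $\partial_tr,\partial_t\Theta\in L^2L^2$ and $\partial_tv\in L^2H^{-1}$, which justifies the differentiations in time below.

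Test \eqref{linear} with $r-\lambda\Delta r$ and $v$. The two terms $\pm\lambda\la\Delta r,\Aa v\ra$ cancel, and we get
\begin{align*}
\frac{E'}2+\nu\|\nabla v\|^2+\lambda\|\Delta r\|^2+\|\nabla r\|^2={}&\la f_0+f_1,v\ra+\la g,r-\lambda\Delta r\ra\\
&+\la\Aa^*r,v\ra-\lambda\la\partial_ku\cdot\nabla r,\partial_kr\ra .
\end{align*}
The last term is $\lesssim\|\nabla u\|\|\nabla r\|_4^2\lesssim E^{1/2}R$. Since $R^2\lesssim\|\Delta r\|^2+E$, the assumptions \eqref{sources} and Young's inequality give \eqref{lin1}.

Next let $I=\la r,\Aa v\ra=\la\Theta,\nabla v\ra$, so that $|I|\lesssim E$. Differentiating,
\[
I'=\la D_tr,\Aa v\ra+\big\la(B'(q)[D_tq])^*r,\nabla v\big\ra+\big\la\PP\Aa^*r,\nu\Delta v+\lambda\Aa^*\Delta r+f_0+f_1\big\ra+K,
\]
where
\[
K=-\la u\cdot\nabla\Theta,\nabla v\ra+\la\PP\Div\Theta,u\cdot\nabla v\ra .
\]

The first term of $I'$ is at least $\frac12\|\Aa v\|^2-C(R^2+\mu^2E)$. In the second term we move the derivative off $v$, and bound it by
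\[
C\|D_tq\|_{H^1}\|r\|_{H^2}\|v\|\lesssim\mu RE^{1/2}.
\]
By \eqref{Astar}, the third term differs from $\la\PP\Aa^*r,f_1\ra$ by at most $C(\nu R\|\nabla v\|+R^2+\mu RE^{1/2})$.

To treat $K$, write $\Div\Theta=\PP\Div\Theta+\nabla\varphi$. Integrate by parts, and use that $u\cdot\nabla v-v\cdot\nabla u$ is divergence free. This yields
\[
K=\int\partial_ju_k\,\partial_k\Theta_{ij}\,v_i-\la\nabla\varphi,v\cdot\nabla u\ra .
\]
Both $\nabla\Theta$ and $\nabla\varphi$ have $H^1$ norm $\lesssim R$. By \eqref{GN},
\[
|K|\lesssim\sqrt p\,R\,\big\||\nabla u||v|\big\|_{p^*}.
\]

Lemma~\ref{korn} gives $\|N(v)\|^2\lesssim\|\Aa v\|^2+\mu^2E$. Subtracting $\varepsilon I'$ from \eqref{lin1}, with $\varepsilon$ small, we obtain \eqref{lin2}.
\end{proof}

\subsection{Higher regularity}
\begin{proposition}\label{higher}
Let $k\geq2$. Every smooth solution on $[0,T]$ satisfies
\[
\sup_{t\le T}\big(\|u\|_{H^k}+\|q\|_{H^{k+1}}\big)+\int_0^T\|q\|_{H^{k+2}}^2\,dt\le C,
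\]
where $C$ depends only on $k$, $T$, the material constants, $\|u_0\|_{H^k}$, $\|q_0\|_{H^{k+1}}$ and $\|f\|_{L^1H^k}$.
\end{proposition}

\begin{proof}
Let $\partial^\alpha$ run over the components of $1,\nabla,\dots,\nabla^k$, and put $(v,r)=(\partial^\alpha u,\partial^\alpha q)$. Then $E$ is comparable to $\|u\|_{H^k}^2+\|q\|_{H^{k+1}}^2$, and $R$ is comparable to $\|q\|_{H^{k+2}}$. This family solves \eqref{linear} with
\begin{align*}
g&=[\partial^\alpha,B]\nabla u-[\partial^\alpha,u\cdot\nabla]q+\partial^\alpha F,\\
f_0&=\lambda\big([\partial^\alpha,\Aa^*]\Delta q+\partial^\alpha\Aa^*F-\partial^\alpha(\Delta q\cdot\nabla q)\big),\\
f_1&=-[\partial^\alpha,u\cdot\nabla]u+\partial^\alpha f .
\end{align*}

We first check \eqref{sources}. The commutators in $g$ are sums of products of a derivative of $\nabla B$ or $\nabla q$ with a derivative of $\nabla u$, of total order at most $k-1$. By \eqref{prod2} and \eqref{bounds},
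\[
\|g\|\lesssim\|\nabla q\|_\infty\|u\|_{H^k}+\|q\|_{W^{k,\infty}}+\|q\|_{H^k}\lesssim\mu E^{1/2}+E^{1/4}R^{1/2}.
\]
Apart from the term containing $F$, the source $f_0$ is a sum of products of a derivative of $\nabla B$ or $\nabla q$ with a derivative of $\nabla q$, of total order at most $k+1$. By \eqref{prod1}, $\|f_0\|\lesssim(1+\|\nabla q\|_\infty)R$. So \eqref{sources} holds.

Since $\|[\partial^\alpha,u\cdot\nabla]u\|\lesssim\|\nabla u\|_\infty\|u\|_{H^k}$, the inequality \eqref{lin1} gives
\begin{equation}\label{Hk}
E'+c_0R^2\le C\big(1+\|q\|_{H^3}^2+\|\nabla u\|_\infty+\|f\|_{H^k}\big)(1+E).
\end{equation}
Note that only the part $1+\|q\|_{H^3}$ of $\mu$ was used to derive \eqref{Hk}.

\medskip
\noindent\emph{The case $k=2$.}
Here we use \eqref{lin2} with $p=\log(e^4+\tilde E)$. The convective part of $\la f_1,v\ra$ vanishes at orders zero and one. At order two it equals
\[
-\la\nabla(u\cdot\nabla\omega),\nabla\omega\ra=-\int\nabla\omega\cdot D\nabla\omega=\int\Delta u\cdot D\Delta u ,
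\]
because $\Delta u=\nabla^\perp\omega$ and $D$ is traceless.

Put $N=N(u)$ and $w=\xi\Delta u-q\Delta\bar u$. By \eqref{bounds} and the definition of $N(v)$,
\[
\|N\|_{H^1}+\|w\|\lesssim\mu,\qquad\|N\|_{H^2}+\|\nabla w\|\lesssim\|N(v)\|+\mu E^{1/2}.
\]
We apply \eqref{stretch} with $\zeta=\Delta u$, then \eqref{BG} and the bound $\|\omega\|_4\lesssim E^{1/4}$. For any $\delta>0$ this gives
\begin{align*}
\Big|\int\Delta u\cdot D\Delta u\Big|&\lesssim\|N\|_\infty E+\|\omega\|_4\,\|\Delta u\|\,\|w\|_4\\
&\lesssim\big(\sqrt p\,\mu+e^{-p}\|N\|_{H^2}\big)E+E^{3/4}\mu^{1/2}\|\nabla w\|^{1/2}\\
&\le\delta\|N(v)\|^2+C_\delta\,p\,\mu^2(1+E).
\end{align*}

For the other terms in \eqref{lin2}, note that $|[\partial^\alpha,u\cdot\nabla]u|\lesssim|\nabla u||v|$. By our choice of $p$,
\[
\big\||\nabla u||v|\big\|_{p^*}\le\|\nabla u\|_{\tilde p}\|v\|\lesssim E^{1/p}E^{1/2}\lesssim E^{1/2}.
\]
Using \eqref{Astar}, we arrive at
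\[
\tilde E'+c_0R^2\le C\big(\mu^2+\|f\|_{H^2}\big)(e^4+\tilde E)\log(e^4+\tilde E).
\]
Since $\mu\in L^2(0,T)$, this proves the claim for $k=2$.

\medskip
\noindent\emph{The case $k\geq3$.}
The $H^2$ bound on $u$ and \eqref{BG} give $\|\nabla u\|_\infty\lesssim\sqrt{\log(e+E)}$. The claim then follows from \eqref{Hk}.
\end{proof}

\subsection{Construction of the solutions}\label{construction}
Suppose first that $u_0,q_0\in H^\infty$ and $f\in C^\infty(\R_+;H^\infty)$. We apply Friedrichs' method to \eqref{complex}; see for instance \cite{BCD}. The Fourier cut-offs are self-adjoint and commute with derivatives. The approximate solutions therefore satisfy \eqref{Hk}, with a constant that depends only on $k$ and $\|u\|_{H^1}+\|q\|_{H^2}$.

For $k=3$ this gives a time of existence that depends only on the $H^3\times H^4$ norm of the data and on $f$. On that interval, \eqref{Hk} bounds all higher norms. Passing to the limit, we obtain a local smooth solution for every $\nu\geq0$, which can be continued as long as its $H^3\times H^4$ norm stays bounded. By Proposition~\ref{higher}, it is global.

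For general data and force, we approximate them by smooth ones in $H^1\times H^2$ and $L^1_{loc}H^1$. The corresponding solutions satisfy \eqref{bounds} uniformly. By the Aubin--Lions lemma, a subsequence converges strongly in $C([0,T];L^2_{loc}\times H^1_{loc})$, and weakly in the spaces appearing in \eqref{bounds}. Every nonlinear term in \eqref{complex} is a product in which at most one factor converges only weakly, once the stress is kept in divergence form. So the limit is a finite enstrophy solution.

By lower semicontinuity the limit satisfies \eqref{bounds}, and hence $\Aa u=D_tq-h$ is bounded in $L^2(0,T;H^1)$. Under the assumptions of (ii), the bounds of Proposition~\ref{higher} pass to the limit in the same way. This proves the existence statements and the bounds in Theorem~\ref{main}.

\section{The uniqueness and the inviscid limit}

Let $(u,q)$ be the solution constructed in Section~\ref{construction}. Let $(u',q')$ be \emph{any} finite enstrophy solution with the same force and with viscosity $\nu'$. We do not assume that $(u',q')$ enjoys the hidden dissipation. In this section the constants also depend on the norms \eqref{class} of $(u',q')$, and we replace $\mu$ by $\mu+\|q'\|_{H^3}$.

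\subsection{The system for the difference}
The pair $(v,r)=(u-u',q-q')$ solves \eqref{linear} with
\begin{align*}
g={}&-v\cdot\nabla q'+(B(q)-B(q'))\nabla u'+F(q)-F(q'),\\
f_0={}&-\lambda\Div\big[(B(q)-B(q'))^*\Delta q'+B(q)^*F(q)-B(q')^*F(q')\big]\\
&-\lambda(\Delta r\cdot\nabla q+\Delta q'\cdot\nabla r),\\
f_1={}&-v\cdot\nabla u'+(\nu-\nu')\Delta u' .
\end{align*}
We have $\|g\|\lesssim\|\nabla q'\|_\infty\|v\|+\|r\|_\infty+\|r\|$ and $\|r\|_\infty\lesssim E^{1/4}R^{1/2}$. The product of an $H^2$ function and an $H^1$ function belongs to $H^1$, so $\|f_0\|\lesssim\mu R$. Thus \eqref{sources} holds and Lemma~\ref{lin} applies.

The quantities $\|v\|_{H^1}$, $R$ and $E$ are bounded. So by \eqref{GN}, for every $p\geq4$,
\begin{equation}\label{interp}
\|v\|_{\tilde p}\lesssim E^{\frac12-\frac1p},\qquad\big\|(|\nabla u|+|\nabla u'|)|v|\big\|_{p^*}\lesssim E^{\frac12-\frac1p}.
\end{equation}

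\subsection{The estimate of the convective term}
Since $\la v\cdot\nabla v,v\ra=0$, we have
\[
\la v\cdot\nabla u',v\ra=\la v\cdot\nabla u,v\ra=\int v\cdot Dv ,
\]
where $D$ is the symmetric gradient of $u$. Let $w=\xi v-q\bar v$. Then $\nabla w=N(v)-\bar v\nabla q$, and therefore
\[
\|w\|_{H^1}\lesssim\|N(v)\|+\mu E^{1/2}.
\]
We apply \eqref{stretch} with $\zeta=v$, then \eqref{GN} and \eqref{interp}. For any $\delta>0$ this gives
\begin{align*}
\Big|\int v\cdot Dv\Big|&\lesssim\|N(u)\|_p\,\|v\|\,\|v\|_{\tilde p}+\|\omega\|\,\|v\|_{\tilde p}\,\|w\|_p\\
&\lesssim\sqrt p\,E^{\frac12-\frac1p}\big(\mu E^{1/2}+\|N(v)\|\big)\\
&\le\delta\|N(v)\|^2+C_\delta\,p\,\mu^2E^{1-\frac2p}.
\end{align*}
Only the $L^2$ norm of the vorticity of $u$ is used here.

The other contributions of $f_1$ to \eqref{lin2} are simpler. By \eqref{Astar} and \eqref{interp},
\[
|\la v\cdot\nabla u',\PP\Aa^*r\ra|\le\delta R^2+C_\delta\,p\,E^{1-\frac2p}.
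\]
The field $2v-\varepsilon\PP\Aa^*r$ is bounded in $H^1$, so the viscous part of $f_1$ contributes at most $C|\nu-\nu'|$.

\subsection{Conclusion}
Inserting these bounds in \eqref{lin2}, we find that for almost every $t$ and every $p\geq4$
\[
\tilde E'\le Cp\,\mu^2\tilde E^{1-\frac2p}+C|\nu-\nu'| .
\]
Let $\Phi=\tilde E+|\nu-\nu'|+\eta$ with $0<\eta<1$, and fix a constant $K_0$ such that $\Phi\le e^{-4}K_0$ on $[0,T]$. The choice $p=\log(K_0/\Phi)$ gives
\[
\Phi'\le C\mu^2\,\Phi\log(K_0/\Phi).
\]
Integrating,
\[
\Phi(t)\le K_0\Big(\frac{\Phi(0)}{K_0}\Big)^{\exp\left(-C\int_0^t\mu^2\,ds\right)} .
\]
Now let $\eta\to0$. If the data and the viscosities coincide, we get $E\equiv0$. This is the uniqueness statement in (i).

It follows that every finite enstrophy solution is the one constructed in Section~\ref{construction}, and so it satisfies \eqref{bounds}. The constants in the last inequality therefore depend only on the quantities listed in (iii), and that inequality gives (iii). The proof of Theorem~\ref{main} is complete. \qed

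\appendix
\section{}

We list the standard inequalities on $\R^2$ that were used above.

\smallskip
\noindent\emph{Interpolation.} There is a constant $C$, independent of $p$, such that
\begin{equation}\label{GN}
\|w\|_p\le C\sqrt p\,\|w\|^{\frac2p}\|\nabla w\|^{1-\frac2p}\quad(2\le p<\infty).
\end{equation}
See \cite[Appendix A]{DZ}. In particular, $\|w\|_{\tilde p}\le C\|w\|^{1-2/p}\|\nabla w\|^{2/p}$ for $p\geq4$. We also use Agmon's inequality $\|w\|_\infty^2\le C\|w\|\,\|w\|_{H^2}$.

\smallskip
\noindent\emph{The logarithmic inequality} \cite{BG}. For every $n\geq1$,
\begin{equation}\label{BG}
\|w\|_\infty\le C\big(\sqrt n\,\|w\|_{H^1}+e^{-n}\|w\|_{H^2}\big).
\end{equation}
To see this, split $\int|\hat w|$ at frequency $e^n$ and apply the Cauchy--Schwarz inequality to each part.

\smallskip
\noindent\emph{Products.} If $|\beta|+|\gamma|\le m$, then H\"older's inequality and the Gagliardo--Nirenberg inequalities give
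\begin{align}
\|\partial^\beta\phi\,\partial^\gamma\psi\|&\lesssim\|\phi\|_\infty\|\psi\|_{H^m}+\|\phi\|_{H^m}\|\psi\|_\infty,\label{prod1}\\
\|\partial^\beta\phi\,\partial^\gamma\psi\|&\lesssim\|\phi\|_\infty\|\psi\|_{H^m}+\|\phi\|_{W^{m,\infty}}\|\psi\|.\label{prod2}
\end{align}
Finally, if $P$ is a polynomial with $P(0)=0$ and $q$ is bounded, then $\|P(q)\|_{H^m}\lesssim\|q\|_{H^m}$ and $\|P(q)\|_{W^{m,\infty}}\lesssim\|q\|_{W^{m,\infty}}$, with constants depending on $\|q\|_\infty$.

\end{document}
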